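\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\RR{{\mathbb R}}
\def\eps{\varepsilon}
\def\vphi{\varphi}
\def\na{\nabla}
\def\pa{\partial}
\def\dv{\operatorname{div}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}\def\cP{{\mathcal P}}\def\cR{{\mathcal R}}\def\cS{{\mathcal S}}
\def\jj{{\mathsf j}}\def\JJ{{\mathsf J}}

\begin{document}
\title{Tanner's law for droplets of arbitrary shape:\\ the small slip limit of the thin film equation\\ in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

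\begin{abstract}
We consider the thin film equation with a small slip length $\eps$, in complete wetting, on a substrate of dimension $d\geq2$. Navier slip is included. We derive from it the quasi-static free boundary problem in which the contact line advances with a speed proportional to the cube of the apparent contact angle (Tanner's law). Given any smooth solution of the limit problem, we round off the edge of the initial drop with a traveling wave profile. We prove that the thin film equation then has a classical solution on the same time interval. Its height, its contact line and the velocity of its contact line converge at the rate $1/|\ln\eps|$. No symmetry is assumed. For round drops we obtain Tanner's spreading law $R\sim t^{1/10}$ with its exact constant. The main new ingredient is an energy inequality for the linearization about a curved advancing front, with constants independent of $\eps$.
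\end{abstract}

\section{Introduction}

\paragraph{The thin film equation with slip.}
In the lubrication approximation, the height $u(t,x)$ of a viscous drop spreading by capillarity on a flat solid obeys a fourth order degenerate parabolic equation with mobility
$$m_\eps(u)=u^3+\eps^{3-n}u^n,$$
see \cite{Greenspan,DM}. Here $x\in\RR^d$, and real drops correspond to $d=2$. The parameter $\eps$ is the slip length, and $n=2$ is Navier's condition. Without slip, a moving contact line would dissipate energy at an infinite rate \cite{HS}. With slip, its speed is expected to be of order $1/|\ln\eps|$. We therefore accelerate time by a factor $L\sim|\ln\eps|$, fixed in \eqref{eq:L} below, and study the complete wetting problem
\begin{equation}\label{eq:tfe}
\begin{cases}
\pa_tu+L\dv\big(m_\eps(u)\na\Delta u\big)=0&\mbox{in }\{u>0\},\\
\na u=0,\quad m_\eps(u)\na\Delta u=0&\mbox{on }\pa\{u>0\}.
\end{cases}
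\end{equation}
A \emph{classical solution} is a continuous, compactly supported function $u\geq0$ on $[0,T]\times\RR^d$ which is $C^1$ in $t$ and $C^4$ in $x$ on $\{u>0,\,t>0\}$, solves the equation there, and attains the boundary values as limits. Throughout, $d\geq 2$ and $\frac32<n<3$.

\paragraph{Tanner's law and the limit problem.}
Tanner \cite{Tanner} found that the edge of a drop advances with a speed proportional to the cube of the apparent contact angle, so that the radius grows like $t^{1/10}$; see also Voinov \cite{Voinov}. For a drop of unit volume and general shape, this suggests that the limit of \eqref{eq:tfe} is the quasi-static model
\begin{equation}\label{eq:qs}
\begin{cases}
-\Delta w=\lambda(t)\mbox{ in }\Omega_t,\qquad \int_{\Omega_t}w\,dx=1,\\[3pt]
w=0\mbox{ and }V=\frac13|\na w|^3\mbox{ on }\pa\Omega_t,
\end{cases}
\end{equation}
where $V$ is the velocity of $\pa\Omega_t$ along its outer normal $\nu$. We call $(\Omega_t,w)$ a \emph{smooth solution} on $[0,T]$ if the $\Omega_t$ are bounded connected $C^\infty$ domains depending smoothly on $t$. We extend $w$ by zero. For classical and viscosity solutions of models of this kind, see \cite{EG} and \cite{GK}.

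\paragraph{Previous results.}
Formal derivations of contact line laws from the thin film equation are given in \cite{Lacey,Hocking,Glasner,KV}. The rigorous results known to us all concern $d=1$. Giacomelli and Otto \cite{GO} proved the spreading rate of the apparent support, with its logarithmic correction, up to multiplicative constants. Giacomelli, Gnann and Otto \cite{GGO} proved Tanner's law for traveling waves, and Gnann and Wisse \cite{GW1} treated traveling waves in partial wetting.

Our starting point is the work of Delgadino and Mellet \cite{DM}, who studied the passage from \eqref{eq:tfe} to \eqref{eq:qs} for weak solutions in one dimension. They showed that the size of the apparent support grows at least as fast as \eqref{eq:qs} predicts. They obtained the velocity law itself for a single drop, under the assumption that $\iint u^\eps(u^\eps_{xx})^2$ converges to its expected limit.

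For a fixed mobility $u^n$, weak solutions in higher dimensions are constructed in \cite{Grun}. Classical solutions with zero contact angle are known for $d=1$ \cite{GGKO,GW2} and for $n=1$ \cite{John,Seis}. For $d=n=2$, Gnann and Petrache \cite{GP} constructed them near a planar traveling wave. These works do not address the limit $\eps\to0$.

\paragraph{The traveling wave and the apparent profile.}
Let $U$ be the solution of
\begin{equation}\label{eq:tw}
(U^2+U^{n-1})U'''=-\tfrac13\mbox{ on }(0,\infty),\qquad U(0)=U'(0)=U''(\infty)=0
\end{equation}
constructed in Appendix \ref{ap:tw}; compare \cite{CG,GGO}. It is increasing, so we can write $U'^2=\psi(U)$. One has $\psi(h)^{3/2}=\ln h+O(\ln\ln h)$ as $h\to\infty$. We set
\begin{equation}\label{eq:L}
L=\psi(1/\eps)^{3/2},\qquad \ell=\eps L^{1/3},\qquad H(r)=\eps\,U(r/\ell),
\end{equation}
with $H=0$ on $(-\infty,0]$. Since $L/|\ln\eps|\to1$, the time scale of \cite{DM} differs from ours by a factor tending to one. With $M(r)=L\,m_\eps(H(r))$ we have
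\begin{equation}\label{eq:MH}
MH'''=-\tfrac13H,
\end{equation}
so that $H(x_1+t/3)$ solves the equation in \eqref{eq:tfe}.

We look for solutions of the form $u=H(\vphi)$, and call $\vphi$ the \emph{apparent profile}. It is uniformly close to $u$, but it meets the substrate with a nonzero slope. Put $S=\na|\na\vphi|^2+\Delta\vphi\na\vphi$. By \eqref{eq:MH}, the flux is
\begin{equation}\label{eq:flux}
L\,m_\eps(u)\na\Delta u=-\tfrac13H|\na\vphi|^2\na\vphi+MH''S+MH'\na\Delta\vphi .
\end{equation}
Dividing \eqref{eq:tfe} by $H'(\vphi)$ gives $\cN(\vphi)=0$ in $\{\vphi>0\}$, where
\begin{multline}\label{eq:N}
\cN(\vphi)=\pa_t\vphi-\tfrac13|\na\vphi|^4+a_1\vphi\,\na\vphi\cdot S+a_2\vphi^2\dv S\\
+a_3\vphi^2\,\na\vphi\cdot\na\Delta\vphi+a_4\vphi^3\Delta^2\vphi .
\end{multline}
The coefficients are the following functions, evaluated at $r=\vphi$:
$$a_1=\frac{(MH'')'-H/3}{rH'},\quad a_2=\frac{MH''}{r^2H'},\quad a_3=\frac{(MH')'}{r^2H'},\quad a_4=\frac M{r^3}.$$

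\paragraph{Main results.}
Given a smooth solution of \eqref{eq:qs}, fix $w_{in}\in C^\infty(\RR^d)$ which equals $w(0,\cdot)$ in $\Omega_0$, is negative outside $\overline\Omega_0$, and equals $-1$ outside a ball. We consider initial data
\begin{equation}\label{eq:in}
u^\eps_{in}=H(\vphi^\eps_{in}),\qquad \|\vphi^\eps_{in}-w_{in}\|_{C^k(\RR^d)}\leq\frac{C_k}{|\ln\eps|}\quad\mbox{for all }k.
\end{equation}
The simplest choice is $u^\eps_{in}=H(w_{in})$.

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $\frac32<n<3$. Let $(\Omega_t,w)$ be any smooth solution of \eqref{eq:qs} on $[0,T]$, and let $u^\eps_{in}$ satisfy \eqref{eq:in}. There are $\eps_0,C>0$ such that, for $\eps<\eps_0$, problem \eqref{eq:tfe} has a classical solution $u^\eps$ on $[0,T]$ with $u^\eps(0)=u^\eps_{in}$ and with the following properties for all $t\in(0,T]$.
\begin{itemize}
\item[(i)] The height converges:
$$\|u^\eps(t)-w(t)\|_{L^\infty(\RR^d)}+\|\na u^\eps(t)-\na w(t)\|^2_{L^2(\RR^d)}\leq\frac C{|\ln\eps|}.$$
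\item[(ii)] The contact line is a graph $\{x+\gamma^\eps(t,x)\nu(t,x):x\in\pa\Omega_t\}$. Its normal velocity $V^\eps$, viewed as a function on $\pa\Omega_t$, satisfies
$$\|\gamma^\eps(t)\|_{C^2(\pa\Omega_t)}+\big\|V^\eps(t)-\tfrac13|\na w(t)|^3\big\|_{L^\infty(\pa\Omega_t)}\leq\frac C{|\ln\eps|}.$$
\item[(iii)] If $u^\eps(t,x)>0$ and $x_0$ lies on the contact line, then
$$\left|\frac{L\,|\na u^\eps(t,x)|^3}{3\,\psi(u^\eps(t,x)/\eps)^{3/2}}-V^\eps(t,x_0)\right|\leq C\Big(\frac1{|\ln\eps|}+|x-x_0|\Big).$$
\end{itemize}
\end{theorem}

Part (iii) is the law $|\na u|^3\approx 3(V/L)\ln(u/\eps)$ of Voinov and Tanner, in a form which remains valid at heights below the slip length. Applying the theorem to a disc gives the exponent $1/10$.

\begin{corollary}\label{cor:disc}
Let $d=2$, let $\Omega_0$ be the disc of radius $R_0$ centered at the origin, and let $T>0$ be arbitrary. For data \eqref{eq:in} and small $\eps$, every point $x$ of the contact line of $u^\eps(t)$, $t\leq T$, satisfies
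$$\Big|\,|x|-\Big(R_0^{10}+\frac{640}{3\pi^3}\,t\Big)^{1/10}\Big|\leq\frac{C_T}{|\ln\eps|}.$$
\end{corollary}

\begin{remark}
The hypotheses concern only the data and the limit problem. The existence of $u^\eps$ up to time $T$ is part of the conclusion, and $u^\eps$ is locally unique (Remark \ref{rem:unique}). We do not prove that every weak solution with the same data coincides with $u^\eps$. We also do not treat rough data, as \cite{DM} does for $d=1$, or singularities of \eqref{eq:qs} such as the merging of drops.
\end{remark}

\paragraph{Formal argument and main difficulties.}
The limit can be read from \eqref{eq:N}. On $\{\vphi=0\}$ the equation reduces to $\pa_t\vphi=\frac13|\na\vphi|^4$, which is Tanner's law. Inside the drop, $a_1$ and $a_2$ are bounded while $a_3\approx3L$ and $a_4\approx L$. The leading term $L\dv(\vphi^3\na\Delta\vphi)$ then forces $\Delta\vphi$ to be constant.

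To make this rigorous we use a strategy known from the Allen--Cahn and Cahn--Hilliard equations \cite{dMS,ABC}: we build an accurate approximate solution and prove that it is stable. The difficulty here is that the expansion proceeds in powers of $1/L$, while the edge of the drop contains all scales between $\eps$ and $1$. We cannot afford to lose any power of $\eps$, and in particular a Gronwall constant of order $L$ would be fatal.

Two properties of the wave resolve this. The first is the pointwise inequality $2H'H''+HH'''\geq\frac13H|H'''|$. Combined with a Rellich identity, it gives an energy inequality for the linearized operator which is uniform in $\eps$ and holds at all transverse wavelengths (Proposition \ref{prop:energy}). The second is that the normal part of this fourth order operator obeys a maximum principle after one integration (Lemma \ref{lem:ode}). This yields Lipschitz bounds up to the contact line. Every other step loses only a fixed power of $L$.

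\paragraph{Organization of the paper.}
Section \ref{sec:prelim} fixes the domain and collects preliminary estimates. Section \ref{sec:approx} constructs the approximate solution. Section \ref{sec:energy} proves the energy inequality, and Section \ref{sec:lin} solves the linearized equation. Theorem \ref{thm:main} and Corollary \ref{cor:disc} are proved in Section \ref{sec:proof}. The traveling wave is treated in Appendix \ref{ap:tw}.

\section{Notation and preliminary estimates}\label{sec:prelim}
We always assume that $\eps$ is small. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ never depend on $\eps$ unless we say so. We fix a smooth cutoff $0\leq\chi\leq1$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and we put
$$\sigma=\tfrac3n-1\in(0,1).$$

\paragraph{Reduction to a fixed domain.}
Write $\Omega=\Omega_0$, $\Gamma=\pa\Omega$ and $r=w(0,\cdot)$. By Hopf's lemma, $r\asymp\operatorname{dist}(\cdot,\Gamma)$, and there is $r_0>0$ such that $\na w\neq0$ in $\overline\Omega_t\cap\{w\leq3r_0\}$ for all $t$. Set $\chi_0=\chi(w/r_0)$ and $e=\chi_0\na w/|\na w|^2$. The flow of $-(\pa_tw)e$ gives diffeomorphisms $\Psi_t:\overline\Omega\to\overline\Omega_t$, which we use to identify functions on these two sets. On the \emph{collar} $\{r\leq r_0\}$ we then have $w=r$. There we use coordinates $(r,y)\in[0,r_0]\times\Gamma$.

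To a function $\xi(t,x)$ on $[0,T]\times\Omega$, small in $W^{1,\infty}(\Omega)$, we associate a map $\Phi$ and a function $\vphi$ on $\Phi(t,\Omega)$ by
\begin{equation}\label{eq:hod}
\Phi=\Psi-\xi e,\qquad \vphi\circ\Phi=w+(1-\chi_0)\xi .
\end{equation}
In the collar this is a hodograph transformation, as in \cite{GGKO,GP}. By the implicit function theorem, the positive part of $\vphi^\eps_{in}$ corresponds to a function $\xi_{in}$ with $L\xi_{in}$ bounded in $C^\infty(\overline\Omega)$. We have to solve
$$\cF(\xi):=\cN(\vphi)\circ\Phi=0,\qquad \xi(0)=\xi_{in}.$$
A variation $\eta$ of $\xi$ produces the variation $\zeta$ of $\vphi$ given by
\begin{equation}\label{eq:good}
\zeta\circ\Phi=\beta\eta,\qquad \beta=1-\chi_0+e\cdot(\na\vphi\circ\Phi).
\end{equation}
This is Alinhac's good unknown \cite{Alinhac}. The factor $\beta$ is a smooth function of $(t,x,\xi,\na\xi)$, equal to $1$ for $\xi=0$. We have
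\begin{equation}\label{eq:DF}
D\cF(\xi)\eta=(\cN'(\vphi)\zeta)\circ\Phi-\eta\,e\cdot(\na\cN(\vphi))\circ\Phi .
\end{equation}

\paragraph{Conormal derivatives.}
As in other singular limits with a boundary layer (see e.g.\ \cite{MR}), we measure regularity with tangential vector fields. Let $Z_1,\dots,Z_m$ generate, over $C^\infty(\overline\Omega)$, the smooth vector fields tangent to $\Gamma$, and let $Z_0=t\pa_t$. In the collar one may think of $t\pa_t$, $r\pa_r$ and $\pa_y$. We write $Z^\alpha$ for a product of $|\alpha|$ of these fields, and
$$f=O_Z(g)\quad\mbox{if}\quad|Z^\alpha f|\leq C_\alpha\,g\ \mbox{ for every }\alpha.$$
We also use the jets
$$\jj\xi=(\xi,\na\xi,rD^2\xi,r^2D^3\xi,r^3D^4\xi),\qquad \JJ\xi=(\pa_t\xi,\jj\xi).$$
The commutator $[Z_i,\JJ]\xi$ is a linear function of $\JJ\xi$ with smooth coefficients.

\paragraph{The traveling wave.}
The following is proved in Appendix \ref{ap:tw}.

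\begin{proposition}\label{prop:tw}
Let $\Lambda(r)=\ln(2+r/\ell)$. On any fixed interval $0<r\leq R$ we have $H\leq rH'\leq2H$ and
\begin{gather}
H'\asymp(\Lambda/L)^{1/3}\min(1,r/\ell)^\sigma,\qquad rH''\asymp H'/\Lambda,\qquad M\asymp\Lambda r^3,\label{eq:size}\\
2H'H''+HH'''\geq\tfrac13H|H'''|,\label{eq:sign}\\
a_1,\ \ a_2,\ \ a_3-3a_4,\ \ ra_4',\ \ rH''/H',\ \ rM'/M\ =O_Z(1),\label{eq:coef}\\
a_4-L,\ \ L(H'-1)\ =O_Z(1+|\ln r|).\label{eq:outer}
\end{gather}
\end{proposition}

Note that $1\lesssim\Lambda\lesssim L$, and that $\Lambda\asymp L$ for $r\geq\ell^{1/2}$. By the chain rule, $r^{k-1}(D^k\vphi)\circ\Phi$ is a smooth function of $(t,x,\jj\xi)$ for $1\leq k\leq4$. Hence
\begin{equation}\label{eq:F}
\cF(\xi)=\beta\,\pa_t\xi+F(t,x,\jj\xi),
\end{equation}
where, for $|p|$ small, $F(t,x,p)$ and all its derivatives along $\pa_t$, $Z_i$, $\pa_p$ are $O(L)$.

\paragraph{An interior estimate.}
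\begin{lemma}\label{lem:int}
Let $b,\varpi$ be smooth positive functions on $\Omega$ with $|\na\ln b|+|\na\ln\varpi|\lesssim1/r$. Let $P=\sum_{|\gamma|=4}p_\gamma(t,x)\pa_x^\gamma$ be uniformly elliptic, with smooth bounded coefficients which are uniformly Lipschitz in $x$. If $\eta\in L^2(0,T';H^3_{loc}(\Omega))$ is a distributional solution of $\pa_t\eta+bP\eta=f$ with zero initial data, then
$$\iint\varpi\big(|\pa_t\eta|^2+b^2|D^4\eta|^2\big)\lesssim\iint\varpi\big(f^2+b^2r^{-2}|D^3\eta|^2\big),$$
with a constant independent of $T'$.
\end{lemma}
\begin{proof}
On a Whitney ball, $b$ and $\varpi$ are comparable to constants. After rescaling $x$ and $t$, the equation is uniformly parabolic on the unit ball. Let $\pi(t)$ be the quadratic polynomial that has the same moments of order at most two as $\eta(t)$, with respect to a fixed bump function. Then $\|\eta-\pi\|_{H^3}\lesssim\|D^3\eta\|_{L^2}$. The equation and one integration by parts give $\|\pa_t\pi\|_{L^2}\lesssim\|f\|_{L^2}+\|D^3\eta\|_{L^2}$. Apply the standard local $L^2$ parabolic estimate to $\eta-\pi$ and sum over the balls.
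\end{proof}

\section{The approximate solution}\label{sec:approx}
Fix an integer $K\geq2$, to be chosen in Section \ref{sec:proof}. Constants may depend on $K$. Put $\rho=L^{-2K}$, $\delta_0=1/(8K)$ and
$$\omega_1(t)=1+(Lt+\rho)^{-\delta_0},\qquad \omega_2(r)=1+r^{-\delta_0}\mathbf 1_{\{r\geq\rho\}}.$$
Then $\omega_1,\omega_2\lesssim L^{1/4}$ and $\int_0^T\omega_1^2\,dt\lesssim1$.

\begin{proposition}\label{prop:approx}
There is $\bar\xi\in C^\infty([0,T]\times\overline\Omega)$ such that
\begin{gather}
\jj\bar\xi=O_Z(1/L),\qquad D^2\bar\xi=O_Z(\omega_1\omega_2/L),\qquad \pa_t\bar\xi,\ \pa_t\na\bar\xi=O_Z(\omega_1),\label{eq:bounds}\\
\cF(\bar\xi)=O_Z(L^{-K}),\qquad \jj\big(\xi_{in}-\bar\xi(0)\big)=O_Z(L^{-K}).\label{eq:resid}
\end{gather}
\end{proposition}

The function $\bar\xi$ consists of a slow part and of an initial layer in the variable $\tau=Lt$. We use the following Fr\'echet spaces, where $j=0,1,2$ and the bounds are required for all $\delta,\delta'>0$.
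\begin{itemize}
\item $\cA^j$ consists of the $f(x)$ with $D^if=O_Z(r^{-\delta})$ for $i\leq j$. We set $\cS^j=C^\infty([0,T];\cA^j)$.
\item $\cR^j$ consists of the $f(\tau,x)$, $\tau>0$, with $D^if=O_Z(r^{-\delta}\tau^{-\delta'})$ for $i\leq j$. Here $Z_0=\tau\pa_\tau$. As $\delta'$ may be large, this includes rapid decay as $\tau\to\infty$.
\item $\cB$ consists of the $f\in\cR^2$ with $\pa_\tau f,\ \pa_\tau\na f=O_Z(\tau^{-\delta})$. Such $f$ satisfy $\jj f=O_Z(1)$ and $\jj(f(\tau)-f(0))=O_Z(\tau^{1/2})$.
\end{itemize}
Taylor's formula in $r$ gives $\cA^j=C^\infty(\overline\Omega)+r^j\cA^0$. In particular $\cA^1$ is an algebra whose elements have smooth traces on $\Gamma$. Fix linear maps $\Pi_t:\cA^1\to C^\infty(\overline\Omega)$, smooth in $t$, such that $\Pi_tf$ has the same trace and the same integral over $\Omega_t$ as $f$, and depends only on these two data.

Let $A_t\eta=\dv(w^3\na\Delta\eta)$, computed in $\Omega_t$. This operator maps $\cA^2$ into $\cA^1$, and $\Pi_tA_t=0$. The construction rests on the following lemma, which is proved at the end of the section.

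\begin{lemma}\label{lem:pinned}
{\rm(a)} If $f\in\cS^1$ and $\Pi_tf=0$ for all $t$, there is $\eta\in\cS^2$ with $A_t\eta=f$.

{\rm(b)} If $f\in\cR^1$, $\eta_0\in\cA^2$ and $\Pi_0(\eta_0+\int_0^\infty f\,d\tau)=0$, there is $\eta\in\cB$ with $\pa_\tau\eta+A_0\eta=f$ and $\eta(0)=\eta_0$.

In both cases, bounded sets of data give bounded sets of solutions.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
\emph{Step 1: structure of $\cF$.} Write
$$\cF(\xi)=\beta\pa_t\xi+L\cF_0(\xi)+\cF_1(\xi),\qquad \cF_0(\xi)=\dv(\vphi^3\na\Delta\vphi)\circ\Phi .$$
By \eqref{eq:coef} and \eqref{eq:outer}, the maps $\beta,\cF_0,\cF_1$ send the $C^1$-small elements of $\cA^2$ smoothly into $\cA^1$. Each seminorm of each of their derivatives in $(t,\xi)$ is bounded, uniformly in $\eps$, by a polynomial in the seminorms of $\xi$. Since $\na\Delta w=0$, we have $\cF_0(0)=0$ and $D\cF_0(0)=A_t$.

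The trace of $\cF(\xi)$ on $\Gamma$ is that of $(\pa_t\vphi-\frac13|\na\vphi|^4)\circ\Phi$. It does not involve $\eps$, and it vanishes for $\xi=0$ by \eqref{eq:qs}. By \eqref{eq:DF}, its linearization at $0$ is
$$B\eta=\pa_t\eta+|\na w|^3\pa_\nu\eta+c\,\eta\qquad\mbox{with $c$ smooth.}$$

Let $\cM(\xi)=\int H(\vphi)\,dx$ be the volume. For $\xi\in\cS^2$ the flux \eqref{eq:flux} vanishes on the boundary. With $\varsigma=H'(\vphi\circ\Phi)\det D\Phi/\det D\Psi$ we get
\begin{equation}\label{eq:mass}
\frac d{dt}\cM(\xi)=\int_{\Omega_t}\varsigma\,\cF(\xi),\qquad D\cM(\xi)\eta=\int_{\Omega_t}\varsigma\beta\eta .
\end{equation}
If $\xi=O(1/L)$ in $\cS^2$, then $\varsigma=1+O(1/L)$ in $\cS^0$, by \eqref{eq:outer}.

\emph{Step 2: the linearized limit problem.} In Lemma \ref{lem:pinned}(a) we may also prescribe $B\eta$, $\frac d{dt}\int_{\Omega_t}\eta$ and $\Pi_0\eta(0)$, with arbitrary smooth data. Indeed, we may add to $\eta$ the harmonic extension of a function $z$ on $\pa\Omega_t$ and a multiple of $w$. The multiple is determined by the integral. What remains is a Cauchy problem $\pa_tz+P_tz=\tilde g$ on $\Gamma$ with smooth data. Here $P_t$ is $|\na w|^3$ times the Dirichlet-to-Neumann map, plus an operator of order zero. It is a first order pseudodifferential operator with positive principal symbol. So this problem is parabolic, and well posed in $C^\infty$ \cite[Chapter 7]{Taylor}.

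\emph{Step 3: iteration.} We claim that for every $k\geq0$ there is $\xi=\xi^s(t)+\xi^f(Lt)$, with $L\xi^s$ bounded in $\cS^2$ and $L\xi^f$ bounded in $\cB$, such that
\begin{gather}
\cF(\xi^s)=L^{-k}R^s,\qquad \cF(\xi^s)|_\Gamma=L^{-k-1}g,\qquad \tfrac d{dt}\cM(\xi^s)=L^{-k-1}h,\label{eq:slow}\\
\cF(\xi)-\cF(\xi^s)=L^{-k}R^f(Lt),\qquad \xi_{in}-\xi(0)=L^{-k-1}\eta_{in}.\label{eq:fast}
\end{gather}
Here $R^s$ is bounded in $\cS^1$, $R^f$ is bounded in $\cR^1$ on $\tau\leq LT$, and $g,h,\eta_{in}$ are bounded in $C^\infty$. Moreover $\eta_{in}=0$ if $k\geq1$.

For $k=0$ take $\xi=0$. Assume the claim for some $k$. We multiply $R^f$ by $\chi(4\tau/(LT))$, so that it is defined for all $\tau>0$. The discarded part is smaller than any power of $1/L$ in $\cR^1$. By \eqref{eq:mass} and \eqref{eq:slow}, $\Pi_tR^s=O(1/L)$. Step 2 provides $\eta^s$, bounded in $\cS^2$, with
\begin{gather*}
A_t\eta^s=-(1-\Pi_t)R^s,\qquad B\eta^s=-g,\qquad \frac d{dt}\int_{\Omega_t}\eta^s=-h,\\
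\Pi_0\eta^s(0)=\Pi_0\Big(\eta_{in}-\int_0^\infty R^f\,d\tau\Big).
\end{gather*}
Thanks to the last condition, Lemma \ref{lem:pinned}(b) provides $\eta^f$, bounded in $\cB$, with
$$\pa_\tau\eta^f+A_0\eta^f=-R^f,\qquad \eta^f(0)=\eta_{in}-\eta^s(0).$$
Add $L^{-k-1}\eta^s$ to $\xi^s$ and $L^{-k-1}\eta^f$ to $\xi^f$. The initial value is now $\xi_{in}$. At a point $\xi^s=O(1/L)$, the differentials of the three expressions in \eqref{eq:slow} are
$$LA_t+O(1),\qquad B+O(1/L),\qquad \frac d{dt}\int_{\Omega_t}(\cdot)+O(1/L).$$
So \eqref{eq:slow} holds with $k+1$ in place of $k$. Next, $\cF(\xi)-\cF(\xi^s)$ equals
$$L\beta(\xi)\pa_\tau\xi^f+[\beta(\xi)-\beta(\xi^s)]\pa_t\xi^s+L[\cF_0(\xi)-\cF_0(\xi^s)]+[\cF_1(\xi)-\cF_1(\xi^s)].$$
Each term vanishes with $\xi^f$, and $\xi^f=O(1/L)$ in $\cB$. Hence the differential with respect to $\xi^s$ is $O(1)$ as a map into $\cR^1$. The differential with respect to $\xi^f$ is $L(\pa_\tau+A_0)+O(1)$, because $\xi=O(1/L)$, $t=\tau/L$, and multiplication by $\tau$ preserves $\cR^1$. So \eqref{eq:fast} also holds with $k+1$.

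\emph{Step 4: removing the singularities at $t=0$ and $r=0$.} Take $k=K+1$ and set
$$\hat\xi(t)=\xi^s(t)+\xi^f(Lt+\rho),\qquad \bar\xi=\hat\xi-\chi(r/\rho)\big(\hat\xi-\hat\xi|_{r=0}-r\,\pa_r\hat\xi|_{r=0}\big).$$
For $r\leq\rho$, the function $\bar\xi$ is affine in $r$, and its second derivatives are controlled by tangential derivatives of $\jj\hat\xi$. So $\bar\xi$ is smooth, and \eqref{eq:bounds} follows from the definitions of $\cS^2$ and $\cB$.

For $t\leq T/2$, the expressions $\cF(\hat\xi)(t)$ and $\cF(\xi)(t+\rho/L)$ have the same fast arguments, so they differ by $O_Z(\rho)$ by \eqref{eq:F}. For $t\geq T/2$ the fast part is smaller than any power of $1/L$. Thus $\cF(\hat\xi)=O_Z(L^{-K})$. Also $\JJ(\bar\xi-\hat\xi)=O_Z(\rho L^{1/4})$, so that $\cF(\bar\xi)-\cF(\hat\xi)=O_Z(\rho L^2)$. Finally $\jj(\hat\xi(0)-\xi_{in})=O_Z(\rho^{1/2})$. This proves \eqref{eq:resid}.
\end{proof}

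\begin{proof}[Proof of Lemma \ref{lem:pinned}]
We prove (b), and then indicate the changes for (a).

\emph{Step 1: reductions.} Subtract $\chi(\tau)\eta_0-\int_\tau^\infty\Pi_0(f-\chi'\eta_0)$ from $\eta$. This reduces the problem to $\eta_0=0$ and $\Pi_0f=0$, so that $f=O_Z(r^{1-\delta}\tau^{-\delta'})$. Next subtract $\eta_1=\chi(\tau/r)\int_0^\tau f$, which lies in $\cR^2$ and vanishes for large $\tau$. The new right-hand side, still called $f$, is in addition $O_Z(\min(r,\tau)^{1-\delta})$. Therefore
\begin{equation}\label{eq:f}
\int_\Omega r^{-1}|Z^\alpha f|^2\lesssim\tau^{2-\delta}\qquad\mbox{for all $\alpha$ and all }\delta>0.
\end{equation}

\emph{Step 2: coercivity.} Let $W$ be the completion of the smooth functions vanishing on $\Gamma$ for the norm $\|\eta\|_W^2=\int|\na\eta|^2+r|D^2\eta|^2+r^3|D^3\eta|^2$. We claim that
\begin{equation}\label{eq:coer}
\|\eta\|_W^2\lesssim\int r^3|\na\Delta\eta|^2+\Big(\int\eta\Big)^2 .
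\end{equation}
Let $c$ be the mean of $\Delta\eta$ against an interior bump function, so that $|c|\lesssim\|\na\eta\|_{L^2}$. The inequalities of Hardy and Poincar\'e give $\int r|\Delta\eta-c|^2\lesssim\int r^3|\na\Delta\eta|^2$ and $\int\eta^2/r\lesssim\int|\na\eta|^2$. Since $\int|\na\eta|^2=-\int\eta(\Delta\eta-c)-c\int\eta$, the right-hand side of \eqref{eq:coer} controls $\int|\na\eta|^2+r(\Delta\eta)^2$. Two integrations by parts give
$$\int r\big(|D^2\eta|^2-(\Delta\eta)^2\big)=\int\Delta r\,|\na\eta|^2-D^2r(\na\eta,\na\eta).$$
There is no boundary term because $\na\eta$ is normal to $\Gamma$. Interior elliptic estimates on Whitney balls bound the third derivatives, and \eqref{eq:coer} follows.

\emph{Step 3: energy estimates.} The variational theory of parabolic equations \cite{Lions}, with pivot space $H^1_0$, gives a unique $\eta\in L^2_{loc}([0,\infty);W)$ with $\eta(0)=0$ and
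$$\frac d{d\tau}\int\na\eta\cdot\na\phi+\int r^3\na\Delta\eta\cdot\na\Delta\phi=-\int f\Delta\phi\qquad\mbox{for all }\phi\in W.$$
This is equivalent to $\pa_\tau\eta+A_0\eta=f$ in distributions. Indeed, every $g\in C_c^\infty(\Omega)$ is of the form $\Delta\phi$, and every $\Delta\phi$ is a limit of such $g$ for the norm $(\int rg^2+r^3|\na g|^2)^{1/2}$. By \eqref{eq:coer} and Lemma \ref{lem:int},
\begin{multline}\label{eq:pinest}
\|\na\eta(\tau)\|_{L^2}^2+\int_0^\tau\Big(\|\eta\|_W^2+\int r^{-1}|\pa_\tau\eta|^2+r^5|D^4\eta|^2\Big)\\
\lesssim\int_0^\tau\Big(\int r^{-1}f^2+\Big(\int\eta\Big)^2\Big).
\end{multline}
Taking $\phi=r$ shows that $\int\eta=-\int\eta_1$, which is $O(\tau^{1-\delta})$ for all $\delta>0$.

The left-hand side of \eqref{eq:pinest} controls $[Z_i,\pa_\tau+A_0]\eta$ in $L^2(r^{-1}dx\,d\tau)$. It also controls $\int Z_i\eta$, up to a factor $\tau$ when $i=0$. We apply \eqref{eq:pinest} successively to $\tau^j\eta$, $j=1,2,\dots$, to obtain decay, and to difference quotients along the flows of the $Z_i$. By induction and \eqref{eq:f}, $\|Z^\alpha\eta(\tau)\|_{H^1_0}\lesssim\tau^{3/2-\delta}$ for all $\alpha$ and all $\delta>0$. Sobolev's inequality then gives
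\begin{equation}\label{eq:half}
\eta=O_Z(r^{1/2}\tau^{3/2-\delta}).
\end{equation}

\emph{Step 4: normal derivatives.} Let $r_1=\min(\tau,r_0)$. For $r\geq r_1$, \eqref{eq:half} gives $D^i\eta=O_Z(\tau^{-\delta})$ for $i\leq2$. For $r\leq r_1$ we write the equation as
$$\pa_r(r^3\pa_r^3\eta)=|\na r|^{-4}\big(f-\tau^{-1}Z_0\eta\big)+\sum_{|\alpha|\leq4}c_\alpha Z^\alpha\eta,\qquad c_\alpha\mbox{ smooth}.$$
The right-hand side is $O_Z(r^{1/2}\tau^{1/2-\delta})$, and $r^3\pa_r^3\eta$ vanishes at $r=0$. We integrate once from $0$, twice from $r_1$ and once more from $0$, and do the same for each $Z^\alpha\eta$. This gives $\eta=O_Z(r\tau^{1-\delta})$. The right-hand side is therefore $O_Z(r^{1-\delta}\tau^{-\delta'})$, and integrating again gives $\eta\in\cR^2$.

Finally $\pa_\tau\eta=f-A_0\eta\in\cR^1$, so $\pa_\tau\na\eta=O_Z(\tau^{-\delta})$ for $r\geq r_1$. This bound extends to $r\leq r_1$ by integrating $\pa_r\pa_\tau\na\eta=O_Z(r^{-\delta}\tau^{-1-\delta'})$. Thus $\eta\in\cB$. The same argument applies to the functions subtracted in Step 1.

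\emph{Part (a).} For each $t$, the Lax--Milgram theorem and \eqref{eq:coer}, applied in $\Omega_t$, give $\eta\in W$ with $\int\eta=0$ and $\int w^3\na\Delta\eta\cdot\na\Delta\phi=-\int f\Delta\phi$ for all $\phi\in W$ of zero mean. This also holds for $\phi=w$, since $\int f=0$. So $A_t\eta=f$. Difference quotients along $\pa_t$ and the $Z_i$ give $\pa_t^j\eta=O_Z(r^{1/2})$, as in Step 3. Step 4 with $r_1=r_0$ gives $\eta\in\cS^2$.
\end{proof}

\section{An energy inequality uniform in $\eps$}\label{sec:energy}
In this section and the next, $\Phi,\vphi,\beta$ are associated with $\bar\xi$, and $\zeta$ is related to $\eta$ by \eqref{eq:good}. Integrals of $\zeta$ are taken over $\Phi(t,\Omega)$, and $H,M,\Lambda,\omega_2$ are evaluated at $\vphi$. We write
$$\theta=H'(\vphi),\qquad \kappa=\tfrac13|\na\vphi|^2,\qquad \zeta_\vphi=\na\vphi\cdot\na\zeta .$$
The function $\Delta\vphi\circ\Phi+\lambda(t)$ depends smoothly on $(t,x,\bar\xi,\na\bar\xi,D^2\bar\xi)$ and vanishes for $\bar\xi=0$. Hence \eqref{eq:bounds} gives
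\begin{equation}\label{eq:phi}
D^2\vphi=O_Z(1),\qquad \Delta\vphi+\lambda=O_Z(\omega_1\omega_2/L),\qquad |\pa_t\vphi|+|\na\pa_t\vphi|\lesssim\omega_1 .
\end{equation}

\paragraph{The linearized operator.}
The boundary of $\Phi(t,\Omega)$ obeys Tanner's law up to a small error. Define $g$ by $g\circ\Phi=\chi(2r/r_0)\,\cF(\bar\xi)|_{r=0}$, so that $g,\na g=O_Z(L^{-K})$. Put
$$v=-\big(\kappa+g|\na\vphi|^{-2}\big)\na\vphi,\qquad \dot\zeta=\pa_t\zeta+v\cdot\na\zeta .$$
Then $\dot\vphi$ vanishes on the boundary, so the domain is transported by $v$, and
\begin{equation}\label{eq:v}
|Dv|\lesssim1,\qquad|\dot\vphi|\lesssim\omega_1\vphi,\qquad|\dot\theta|\lesssim\omega_1\theta .
\end{equation}
We work with the slightly modified linearization
\begin{equation}\label{eq:P}
\cP\eta=(\cL\zeta)\circ\Phi:=D\cF(\bar\xi)\eta-\big(g|\na\vphi|^{-2}\zeta_\vphi\big)\circ\Phi .
\end{equation}
The variation of $u=H(\vphi)$ is $\theta\zeta$, and $\Delta(\theta\zeta)=q+\zeta\Delta\theta$ with
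\begin{equation}\label{eq:q}
q=\theta^{-1}\dv(\theta^2\na\zeta)=\theta\Delta\zeta+2H''\zeta_\vphi .
\end{equation}
By \eqref{eq:MH}, $M\Delta\theta=-\kappa H+MH''\Delta\vphi$. The variation of the flux is $M\na q+M\Delta\theta\,\na\zeta$ plus a multiple of $\zeta$. This multiple is found by adding a constant to $\vphi$ in \eqref{eq:flux}. With \eqref{eq:DF} we obtain
\begin{equation}\label{eq:Lin}
\cL\zeta=\dot\zeta+\theta^{-1}\dv\big(M\na q-\kappa H\na\zeta+MH''\Delta\vphi\,\na\zeta\big)+b\cdot\na\zeta+c\,\zeta,
\end{equation}
where
$$b=\theta^{-1}\big((MH'')'S+(MH')'\na\Delta\vphi\big),\qquad c=\cN'(\vphi)1-\big((e/\beta)\circ\Phi^{-1}\big)\cdot\na\cN(\vphi).$$
In \eqref{eq:N}, the coefficients of size $L$ multiply only derivatives of $\Delta\vphi$. So \eqref{eq:coef} and \eqref{eq:phi} give
\begin{equation}\label{eq:bc}
|b|\lesssim\omega_1\omega_2\,\vphi,\qquad|c|\lesssim\omega_1\omega_2 .
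\end{equation}

\paragraph{Energy and dissipation.}
Introduce the weight
$$\mu(r)=H'(r)^2\Big(1+\frac1{r\Lambda(r)}\Big)\asymp H'^2+(H'^2)',$$
whose integral is bounded. We write $\|\cdot\|_\mu$ for the $L^2$ norm with weight $\mu(r)$ on $\Omega$, or with the comparable weight $\mu(\vphi)$ on $\Phi(t,\Omega)$. Set
$$\langle\zeta\rangle=\int\theta\zeta,\qquad \cE=\int\theta^2|\na\zeta|^2+\langle\zeta\rangle^2,\qquad \cD=\int M|\na q|^2+\|\na\zeta\|_\mu^2 .$$
The following is the central estimate of the paper.

\begin{proposition}\label{prop:energy}
If $\JJ\eta\in L^2(0,T;L^2_\mu)$, then $\cE$ is absolutely continuous and, for a.e.\ $t$,
$$\int\theta\,(\langle\zeta\rangle-q)\,\cL\zeta\ \geq\ \frac12\frac{d\cE}{dt}+c_0\cD-C\omega_1^2\cE,$$
with $c_0,C>0$ independent of $\eps$.
\end{proposition}

We need some weighted inequalities, whose proof we postpone.

\begin{lemma}\label{lem:hardy}
For every $t$ and all $\zeta$, $f$,
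\begin{gather}
\|\omega_2\zeta\|_\mu^2\lesssim\cE,\label{eq:H1}\\
\int\theta\,(|\langle\zeta\rangle|+|q|)\,|f|\lesssim(\cE+\cD)^{1/2}\|f\|_\mu,\label{eq:H2}\\
\|\vphi D^2\zeta\|_\mu^2+\|\vphi^2D^3\zeta\|_\mu^2\lesssim\cE+\cD.\label{eq:H3}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:energy}]
The integrations by parts below produce no boundary terms. To see this, insert the cutoff $1-\chi(\vphi/s)$. By \eqref{eq:size} and \eqref{eq:v}, the terms in which it is differentiated are bounded by $C_\eps\int_{\{r<2s\}}(\mu|\JJ\eta|^2+\langle\zeta\rangle^2)$. This tends to zero in $L^1(0,T)$ as $s\to0$.

\emph{The transport term and the fourth order term.} The transport formula, \eqref{eq:v} and \eqref{eq:H1} give
$$\int\theta(\langle\zeta\rangle-q)\dot\zeta=\frac12\frac{d\cE}{dt}+O(\omega_1\cE).$$
Moreover $\int(\langle\zeta\rangle-q)\dv(M\na q)=\int M|\na q|^2$.

\emph{Error terms.} Since $MH''^2\lesssim\theta^2$, the term containing $\Delta\vphi$ contributes
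$$\int MH''\Delta\vphi\,\na\zeta\cdot\na q=O(\cE^{1/2}\cD^{1/2}).$$
We have $\vphi\mu\lesssim\theta^2$ and $\vphi\omega_2^2\lesssim1$. So \eqref{eq:bc} and \eqref{eq:H1} give $\|b\cdot\na\zeta+c\zeta\|_\mu^2\lesssim\omega_1^2\cE$. By \eqref{eq:H2}, these two terms contribute $O(\omega_1\cE^{1/2}(\cE+\cD)^{1/2})$. The same bound holds for $\int qH\na\kappa\cdot\na\zeta$, because $H\leq\vphi\theta$.

\emph{The second order term.} Apart from the last integral, $\int q\dv(\kappa H\na\zeta)$ equals
\begin{align*}
I&=\int\kappa\,(\theta\Delta\zeta+2H''\zeta_\vphi)(H\Delta\zeta+\theta\zeta_\vphi)\\
&=\int\kappa\big[H\theta(\Delta\zeta)^2+G\,\zeta_\vphi\Delta\zeta+2\theta H''\zeta_\vphi^2\big],
\end{align*}
where $G=H'^2+2HH''\lesssim\theta^2$. We apply Rellich's identity
$$\int(\mathbf w\cdot\na\zeta)\Delta\zeta=\int\tfrac12\dv\mathbf w\,|\na\zeta|^2-D\mathbf w(\na\zeta,\na\zeta)$$
to $\mathbf w=\kappa G\na\vphi$. As $D^2\vphi$ is bounded, this gives
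$$\int\kappa G\,\zeta_\vphi\Delta\zeta=\int\kappa G'\big(\tfrac12|\na\vphi|^2|\na\zeta|^2-\zeta_\vphi^2\big)+O(\cE).$$
Now $G'=4\theta H''+2HH'''$ and $H'''<0$. Therefore
\begin{multline*}
I=\int\kappa\Big[H\theta(\Delta\zeta)^2+(2\theta H''+HH''')\big(|\na\vphi|^2|\na\zeta|^2-\zeta_\vphi^2\big)+H|H'''|\,\zeta_\vphi^2\Big]\\+O(\cE).
\end{multline*}
By \eqref{eq:sign}, the bracket is at least $\frac13H|H'''|\,|\na\vphi|^2|\na\zeta|^2$. By \eqref{eq:MH} and \eqref{eq:size}, $H|H'''|\asymp\theta^2/(\vphi\Lambda)$. In the collar $|\na\vphi|\gtrsim1$, and outside it $\mu\lesssim\theta^2$. Hence $I\geq c_1\|\na\zeta\|_\mu^2-C\cE$ with $c_1>0$. Adding all the terms and using Young's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hardy}]
The functions $\theta$ and $\Lambda$ are increasing in $r$. For a function $z(r)$ vanishing at $r_0$, this gives
$$\theta|z|\leq\int_r^{r_0}\!\theta|z'|,\qquad\int_0^{r_0}(\theta^2)'z^2\leq2\int_0^{r_0}\!\theta^2|zz'|,\qquad\int_0^{r_0}\!\Lambda rz^2\leq\int_0^{r_0}\!\Lambda r^3z'^2 .$$
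For the last inequality, integrate by parts and use $\int_0^r\Lambda s\,ds\leq\Lambda r^2/2$. We combine these with Poincar\'e's inequality on the connected set $\{\vphi>r_0/2\}$, where $\theta\asymp1$ and $M\asymp\Lambda\asymp L$. A bar denotes the mean against a bump function supported in this set.

The first two inequalities give
$$\sup_{r\leq r_0}\theta^2\!\int_\Gamma|\zeta-\bar\zeta|^2dy+\|\zeta-\bar\zeta\|_\mu^2\lesssim\int\theta^2|\na\zeta|^2 .$$
It follows that $\bar\zeta^2\lesssim\cE$. For $r\geq\rho$ we have $\Lambda\asymp L$, and $\int_\rho^{r_0}r^{-2\delta_0}(1+\frac1{Lr})\,dr\lesssim1$ because $\rho^{-2\delta_0}=L^{1/2}$. This proves \eqref{eq:H1}.

The third inequality gives $\int\Lambda\vphi|q-\bar q|^2\lesssim\cD$, and one integration by parts gives $\bar q^2\lesssim\cE$. Since $\theta^2/\mu\leq\min(1,\Lambda\vphi)$, we get $\int\theta^2q^2/\mu\lesssim\cE+\cD$. This implies \eqref{eq:H2}.

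Finally, apply interior elliptic estimates to \eqref{eq:q} on Whitney balls. They bound the left-hand side of \eqref{eq:H3} by $C\|\na\zeta\|_\mu^2+C\int(\vphi q^2+\vphi^3|\na q|^2)$. This is $O(\cE+\cD)$, because $\vphi\lesssim\theta^2/\mu$ and $\vphi^3\lesssim M$.
\end{proof}

\section{The linearized equation}\label{sec:lin}
Let $N=2d+10$, and let $Y$ be the Banach space with norm
$$\|f\|_Y=\sum_{|\alpha|\leq N}\big\|t^{-\sigma-1/2}Z^\alpha f\big\|_{L^2(0,T;L^2_\mu)}+\sum_{|\alpha|\leq N/2}\|Z^\alpha f\|_{L^\infty((0,T)\times\Omega)} .$$
Let $X$ be the space of $\eta$ with $\eta(0)=0$ and $\|\eta\|_X:=\|\JJ\eta\|_Y<\infty$.

\begin{proposition}\label{prop:lin}
The operator $\cP:X\to Y$ is invertible and $\|\cP^{-1}\|\lesssim L^{C_0}$. The exponent $C_0$ depends only on $d$, and in particular not on $K$.
\end{proposition}

The pointwise bounds come from the normal part of $\cL$. For $\vphi=r$ and $\zeta=\zeta(r)$ on a half line, \eqref{eq:MH} turns the divergence term in \eqref{eq:Lin} into
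$$\cK\zeta=\theta^{-1}\big(M\theta\zeta'''+3MH''\zeta''-H\zeta'\big)' .$$

\begin{lemma}\label{lem:ode}
Let $\zeta\in C^4((0,r_0])$, and assume that $r^{\sigma+k-1}\zeta^{(k)}$ is bounded for $k=1,2,3$. Then
$$\sum_{k=1}^4\|r^{k-1}\zeta^{(k)}\|_{L^\infty}\lesssim\|\cK\zeta\|_{L^\infty}+|\zeta'(r_0)| .$$
\end{lemma}

We prove the lemma after the proposition.

\begin{proof}[Proof of Proposition \ref{prop:lin}]
\emph{Step 1: a priori estimate.} Let $\JJ\eta\in L^2(0,T;L^2_\mu)$, $\eta(0)=0$ and $\cP\eta=f$. Proposition \ref{prop:energy}, \eqref{eq:H2} and Gronwall's lemma give
$$\int_0^{T'}(\cE+\cD)\lesssim\int_0^{T'}\|f\|_\mu^2\qquad\mbox{for all }T'\leq T.$$
By Lemma \ref{lem:hardy}, this controls the components of $\jj\eta$ of order at most three. By \eqref{eq:F}, $\beta^{-1}\cP\eta$ equals $\pa_t\eta+M(r)P\eta$ plus $O(L)$ times these components, with $P$ as in Lemma \ref{lem:int}. That lemma gives
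\begin{equation}\label{eq:mr}
\int_0^{T'}\|\JJ\eta\|_\mu^2\lesssim L^2\int_0^{T'}\|\cP\eta\|_\mu^2 .
\end{equation}
Integrating in $T'$ against $T'^{-2-2\sigma}$ shows that \eqref{eq:mr} remains true with the weight $t^{-1-2\sigma}$ on both sides.

\emph{Step 2: existence.} In this step constants may depend on $\eps$. Let $\phi$ be a smooth function on the moving domain which vanishes near the lateral boundary and near $t=T$. For each $t$, define $\zeta^\phi$ by
$$\int\theta^2\na\zeta^\phi\cdot\na\zeta+\langle\zeta^\phi\rangle\langle\zeta\rangle=\int\theta\phi\zeta\qquad\mbox{for all $\zeta$ with }\cE(\zeta)<\infty.$$
For this function we have $\langle\zeta^\phi\rangle-q=\phi$ and $\cE=\int\theta\phi\zeta^\phi$.

We check that Proposition \ref{prop:energy} applies to $\zeta^\phi$. Pull back to $\Omega$. Difference quotients show that all $\pa_t^jZ^\alpha\zeta^\phi$ have bounded energy, so they lie in $L^2_\mu$ by \eqref{eq:H1}. Let $\mathcal J$ be $\na\vphi\cdot\na\zeta^\phi$ times the Jacobian of the coordinates $(r,y)$. The equation then reads $\pa_r(\theta^2\mathcal J)=\theta h$ with $h\in L^2$, and the natural boundary condition is $\theta^2\mathcal J=0$ at $r=0$. Hence $\theta|\mathcal J|\leq r^{1/2}\|h(\cdot,y)\|_{L^2(0,r_0)}$, and so $\na\zeta^\phi\in L^2_\mu$. Interior elliptic estimates give the remaining components of the jet.

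We now use Lions' lemma \cite[Chapter III]{Lions}. Let $\Theta$ be a subspace of a Hilbert space $\mathbb H$. Let $\mathfrak b$ be a bilinear form on $\mathbb H\times\Theta$, continuous in its first argument, with $\mathfrak b(\zeta,\zeta)\gtrsim\|\zeta\|^2_{\mathbb H}$ on $\Theta$. The lemma states that every bounded functional on $\Theta$ equals $\mathfrak b(\zeta,\cdot)$ for some $\zeta\in\mathbb H$.

Take for $\mathbb H$ the space of $\zeta$ with $\zeta,\na\zeta,\vphi D^2\zeta,\vphi^2D^3\zeta\in L^2(0,T;L^2_\mu)$. Take $\Theta=\{\zeta^\phi\}$ and
$$\mathfrak b(\zeta,\zeta^\phi)=\iint\zeta\,\cL^*(e^{-\gamma t}\theta\phi),$$
where $\cL^*$ is the formal adjoint. Then
$$\mathfrak b(\zeta^\phi,\zeta^\phi)=\cE|_{t=0}+\iint e^{-\gamma t}\theta\phi\,\cL\zeta^\phi .$$
For large $\gamma$ this is coercive, by Proposition \ref{prop:energy} and Lemma \ref{lem:hardy}. For $f\in L^2(0,T;L^2_\mu)$, the functional $\iint e^{-\gamma t}\theta\phi\,(f\circ\Phi^{-1})$ is bounded by \eqref{eq:H2}. We obtain a distributional solution of $\cP\eta=f$ with zero initial data. By Lemma \ref{lem:int} it satisfies $\JJ\eta\in L^2(0,T;L^2_\mu)$, and by \eqref{eq:mr} it is unique.

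\emph{Step 3: conormal derivatives.} Let $f\in Y$. We have $\cP\eta=\mathbf c\cdot\JJ\eta$ with $\mathbf c=O_Z(L)$, and each commutator $[Z_i,\cP]$ has the same form. The flows of the $Z_i$ preserve $(0,T)\times\Omega$, provided that the flow of $Z_0$ is run backwards. They change the weights by bounded factors. So we may apply the weighted form of \eqref{eq:mr} to difference quotients. By induction on $|\alpha|\leq N$,
\begin{equation}\label{eq:comm}
\cP Z^\alpha\eta=Z^\alpha f+\sum_{|\alpha'|<|\alpha|}O_Z(L)\cdot\JJ Z^{\alpha'}\eta
\end{equation}
and
$$\|t^{-\sigma-1/2}\JJ Z^\alpha\eta\|_{L^2(0,T;L^2_\mu)}\lesssim E:=L^{2N+1}\|f\|_Y .$$

\emph{Step 4: pointwise bounds.} By \eqref{eq:size} and $\ell\leq1$, we have $r\mu\gtrsim L^{-2}r^{2\sigma}$. Sobolev's inequality, in the variables $(\ln t,\ln r,y)$ in the collar and $(\ln t,x)$ outside it, gives
\begin{equation}\label{eq:sob}
|\JJ Z^\alpha\eta|\lesssim LE\,(t/r)^\sigma\qquad\mbox{for }|\alpha|\leq N-d-1 .
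\end{equation}
This is the required bound outside the collar. For $r\geq r_0t/T$ we integrate \eqref{eq:sob} in time. For smaller $r$ we then integrate it in $r$, using $\sigma<1$. In both cases $|Z^\alpha\eta|\lesssim LE\,t$. Since $\pa_t=t^{-1}Z_0$ and $N/2+4=N-d-1$, every $\tilde\eta=Z^\alpha\eta$ with $|\alpha|\leq N/2$ satisfies
\begin{equation}\label{eq:tan}
[\tilde\eta]:=|\pa_t\tilde\eta|+\sum_{|\alpha'|\leq4}|Z^{\alpha'}\tilde\eta|\lesssim LE .
\end{equation}
In the collar, this bounds all of $\JJ\tilde\eta$ except the purely normal derivatives $r^{k-1}\pa_r^k\tilde\eta$.

Express \eqref{eq:Lin} in the coordinates $(t,r,y)$, in which $\vphi=r$. A term containing a tangential derivative of $\tilde\eta$ is $O(L)[\tilde\eta]$. So is a term of the form $O(Lr)\,\jj\tilde\eta$. By \eqref{eq:bounds}, \eqref{eq:phi}, \eqref{eq:v} and \eqref{eq:bc}, this bound applies to $\dot\zeta$, to the terms containing $b$, $c$ or $\Delta\vphi$, and to all terms in which a derivative falls on $\beta$ or on the Jacobian matrix of the coordinates. What is left is the normal operator:
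$$\cP\tilde\eta=\beta|\na\vphi|^4\,\cK\tilde\eta+O(L)[\tilde\eta].$$
By \eqref{eq:sob}, Lemma \ref{lem:ode} applies for each $(t,y)$. It gives
$$\|\JJ\tilde\eta\|_{L^\infty}\lesssim\|\cP\tilde\eta\|_{L^\infty}+L^2E.$$
An induction on $|\alpha|\leq N/2$, based on \eqref{eq:comm}, completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ode}]
Let $z=\zeta'$. For fixed $\eps$, \eqref{eq:size} shows that $M\theta z''+3MH''z'-Hz=O(r)$ as $r\to0$. Integrating from $0$, we get
\begin{equation}\label{eq:C}
\mathcal Cz:=z-\frac MH\big(\theta z''+3H''z'\big)=f,\qquad f=-\frac1H\int_0^rH'\,\cK\zeta .
\end{equation}
Here $|f|+|rf'|\lesssim\|\cK\zeta\|_{L^\infty}$. A direct computation with \eqref{eq:MH} gives
$$\mathcal C(\theta^{-2})=\Big(1+\frac{2MH'''}H\Big)\theta^{-2}=\tfrac13\theta^{-2}>0 .$$
As $r\to0$, $\theta^{-2}$ grows like $r^{-2\sigma}$, which is faster than $z$. So for $s>0$ the function $\pm z-s\theta^{-2}$ attains its maximum on $(0,r_0]$. At an interior maximum its value is at most $\|f\|_{L^\infty}$. Letting $s\to0$ gives $|z|\leq\|f\|_{L^\infty}+|z(r_0)|$.

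Now write \eqref{eq:C} as
$$r^2z''+3\frac{rH''}\theta\,rz'=\frac{r^2H}{M\theta}(z-f).$$
The coefficients are $O_Z(1)$. Interpolation on dyadic intervals bounds $rz'$ and $r^2z''$. Applying $r\pa_r$ to the equation bounds $r^3z'''$.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:disc}}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $C_0\geq2$. Choose $K$ with $(1-\sigma)K\geq2C_0+5$, and put $t_0=L^{-K}$.

\emph{Step 1: adjustment at $t=0$.} Let $\eta_0=\xi_{in}-\bar\xi(0)$, and let $R$ be the value of $\cF/\beta$ at $\bar\xi+\eta_0$. By \eqref{eq:F} and \eqref{eq:resid}, $R=O_Z(Lt_0)$. Since $D^2(\bar\xi+\eta_0)=O_Z(1)$, the last four terms of \eqref{eq:N} are $O_Z(Lr)$. Together with \eqref{eq:bounds}, this gives $\na R=O_Z(L)$. Set
$$\eta_1(t)=-\int_0^t\chi(s/t_0)R(s)\,ds,\qquad \xi^\sharp=\bar\xi+\eta_0+\eta_1 .$$
Then $\xi^\sharp(0)=\xi_{in}$, $\jj\eta_1=O_Z(L\min(t,t_0))$ and $\JJ(\xi^\sharp-\bar\xi)=O_Z(Lt_0)$. For $t\leq t_0$ the term $\beta\pa_t\eta_1$ cancels $\cF(\bar\xi+\eta_0)$. So \eqref{eq:F} gives $\cF(\xi^\sharp)=O_Z(L^2\min(t,t_0))$. As $0<\sigma<1$, it follows that
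$$\|\cF(\xi^\sharp)\|_Y\lesssim L^2t_0^{1-\sigma}\leq L^{-2C_0-3}.$$

\emph{Step 2: fixed point.} Let $Q(\eta)=\cF(\xi^\sharp+\eta)-\cF(\xi^\sharp)-\cP\eta$, and let $\eta,\eta'$ lie in the ball of radius $\varrho=L^{-C_0-2}$ in $X$. By \eqref{eq:F} and \eqref{eq:P}, $Q(\eta)-Q(\eta')$ is the product of $\JJ(\eta-\eta')$ with a coefficient. Up to a term $O_Z(t_0)$, this coefficient is a function of $(t,x)$, $\JJ(\xi^\sharp-\bar\xi)$, $\JJ\eta$ and $\JJ\eta'$ which vanishes with these three jets and has derivatives $O(L)$.

When we apply $Z^\alpha$ with $|\alpha|\leq N$, at most one factor carries more than $N/2$ derivatives. If it is one of the factors involving $\eta$ or $\eta'$, we estimate it in the weighted $L^2$ norm. Otherwise we do so for the factor involving $\eta-\eta'$. All other factors are estimated in $L^\infty$. This gives
$$\|Q(\eta)-Q(\eta')\|_Y\lesssim L(Lt_0+\varrho)\|\eta-\eta'\|_X\lesssim L^{-C_0-1}\|\eta-\eta'\|_X .$$
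By Proposition \ref{prop:lin}, for small $\eps$ the map $\eta\mapsto-\cP^{-1}(\cF(\xi^\sharp)+Q(\eta))$ is a contraction of the ball into itself. Its fixed point gives $\xi=\xi^\sharp+\eta$ with
\begin{equation}\label{eq:final}
\cF(\xi)=0,\qquad\xi(0)=\xi_{in},\qquad|Z^\alpha\JJ(\xi-\bar\xi)|\lesssim L^{-4}\quad\mbox{for }|\alpha|\leq N/2 .
\end{equation}

\emph{Step 3: conclusion.} Let $\Phi$ and $\vphi$ now be associated with $\xi$. Since $\jj\xi=O(1/L)$, the map $\Phi(t,\cdot)$ is bi-Lipschitz. Set $u^\eps=H(\vphi)$ on $\Phi(t,\Omega)$ and $u^\eps=0$ elsewhere. It solves the equation in $\{u^\eps>0\}$. We have $|\na u^\eps|\lesssim H'(\vphi)$, and the flux \eqref{eq:flux} is $O(LH(\vphi))$. Both vanish at the contact line, so $u^\eps$ is a classical solution.

By \eqref{eq:hod}, the differences $\Phi-\Psi$, $\vphi\circ\Phi-w$ and $\na\vphi\circ\Phi-\na w$ are $O(1/L)$. The sets $\Phi(t,\Omega)$ and $\Omega_t$ differ by a set of measure $O(1/L)$. Together with the bound on $H'-1$ in \eqref{eq:outer}, this proves (i).

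The contact line is the normal graph of $\gamma^\eps=\xi/|\na w|$, which is $O(1/L)$ in $C^2(\pa\Omega_t)$. On $\Gamma$, $\cF(\bar\xi)$ equals $\beta\pa_t\bar\xi$ plus a fixed smooth function of $(t,x,\bar\xi,\na\bar\xi)$ which vanishes for $\bar\xi=0$. So $\pa_t\bar\xi=O(1/L)$ on $\Gamma$. By \eqref{eq:final}, $\pa_t\xi$ is continuous up to $\Gamma$ for $t>0$ and obeys the same bound there. This proves (ii).

Finally, $H'^3=\psi(H/\eps)^{3/2}/L$, so the quotient in (iii) equals $\frac13|\na\vphi(t,x)|^3$. Thus (iii) follows from (ii) and the smoothness of $w$.
\end{proof}

\begin{remark}\label{rem:unique}
The solution is unique among those with $|\JJ(\xi-\bar\xi)|\leq L^{-3}$. Indeed, the difference $\eta$ of two such solutions with the same initial value satisfies $|\cP\eta|\lesssim L^{-2}|\JJ\eta|$, and \eqref{eq:mr} gives $\eta=0$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
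On the disc of radius $R$ we have $w=\frac2{\pi R^2}(1-|x|^2/R^2)$, with boundary slope $4/(\pi R^3)$. So \eqref{eq:qs} reduces to $\dot R=\frac{64}{3\pi^3}R^{-9}$. Its solution $R^{10}=R_0^{10}+\frac{640}{3\pi^3}t$ is smooth for all $t\geq0$, and Theorem \ref{thm:main}(ii) applies.
\end{proof}

\appendix
\section{The traveling wave: Proof of Proposition \ref{prop:tw}}\label{ap:tw}

\paragraph{Existence.}
As in \cite{CG,GGO}, the substitution $U'^2=\psi(U)$ turns \eqref{eq:tw} into
$$-\psi''=k\,\psi^{-1/2},\qquad k(h)=\tfrac23\big(h^2+h^{n-1}\big)^{-1}.$$
Let $y=h^{3-n}$ and $\psi_*=(\ln(1+y))^{2/3}$, and put
$$\vartheta=\frac{h\psi_*'}{\psi_*}=\frac{2(3-n)}3\,\frac y{(1+y)\ln(1+y)}.$$
Then $0<\vartheta\leq\frac23(3-n)<1$ and $-(3-n)\vartheta\leq h\vartheta'\leq0$. Hence
$$-h^2\psi_*''/\psi_*=\vartheta(1-\vartheta)-h\vartheta'\asymp\vartheta\asymp h^2k\,\psi_*^{-3/2}.$$
So a small and a large multiple of $\psi_*$ are ordered sub- and supersolutions. Solving between them on $[1/j,j]$ and letting $j\to\infty$ gives a solution $\psi\asymp\psi_*$ on $(0,\infty)$. It is positive, concave and sublinear, so $\psi'(\infty)=0$ and $\psi'=\int_h^\infty k\psi^{-1/2}\asymp\psi_*'$.

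Define $U$ by $z=\int_0^{U(z)}\psi^{-1/2}$. Then $U''=\frac12\psi'$ and $U'''=\frac12\psi''\psi^{1/2}$, and \eqref{eq:tw} holds. Since $\psi$ is increasing and concave, $U\leq zU'\leq2U$. Hence $U/z\asymp(\ln(1+U^{3-n}))^{1/3}$. This gives $U\asymp z^{3/n}$ for $z\leq1$ and $U\asymp z(\ln(2+z))^{1/3}$ for $z\geq1$. Also $zU''/U'\asymp\vartheta(U)\asymp1/\ln(2+z)$. Rescaling gives \eqref{eq:size}.

\paragraph{The sign condition and the behavior at infinity.}
We have
$$\frac{\psi'(h)}{h|\psi''(h)|}=\int_1^\infty\frac{k(hs)}{k(h)}\Big(\frac{\psi(h)}{\psi(hs)}\Big)^{1/2}ds .$$
For $s\geq1$, $k(hs)\geq s^{-2}k(h)$, and $\psi(hs)\leq s\psi(h)$ by concavity. So the integral is at least $\int_1^\infty s^{-5/2}ds=\frac23$. This says that $2U'U''\geq\frac43U|U'''|$, which is \eqref{eq:sign}.

For large $h$ we have $1\leq\psi(hs)/\psi(h)\leq s^{C/\ln h}$, so the integral is $1+O(1/\ln h)$. Therefore $h(\psi^{3/2})'=1+O(1/\ln h)$, and $\psi^{3/2}=\ln h+O(\ln\ln h)$.

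\paragraph{Derivatives.}
Consider
$$p_1=\frac{rH'}H-1,\qquad p_2=\frac{rH''}{H'},\qquad p_3=\frac1{1+(H/\eps)^{3-n}},\qquad p_4=\frac1{a_4}.$$
All four are nonnegative and $O(1/\Lambda)$. For $p_1$, this follows from $rH'-H=\int_0^rsH''\,ds$ and \eqref{eq:size}. Put
$$\varkappa=ra_4'/a_4=3p_1-(3-n)p_3(1+p_1).$$
By \eqref{eq:MH},
\begin{align*}
rp_1'&=(1+p_1)(p_2-p_1),& rp_2'&=p_2-p_2^2-\frac{p_4}{3(1+p_1)},\\
rp_3'&=-(3-n)p_3(1-p_3)(1+p_1),& rp_4'&=-\varkappa p_4 .
\end{align*}
This is a smooth autonomous system for $p=(p_1,\dots,p_4)$ whose right-hand side vanishes at $p=0$. So if $G$ is smooth and $G(0)=0$, then $G(p)=O_Z(1/\Lambda)$ and $a_4G(p)=O_Z(1)$. Now \eqref{eq:coef} follows from $rM'/M=3+\varkappa$ and
$$a_1=a_4(3+\varkappa)p_2-\frac2{3(1+p_1)},\qquad a_2=a_4p_2,\qquad a_3=a_4(3+\varkappa+p_2).$$

Let $r_*$ be the point where $H=1$. By \eqref{eq:L}, $H'(r_*)=1$. Hence $r_*=1+p_1(r_*)=1+O(1/L)$ and $a_4(r_*)=L+O(1)$. Integrating $ra_4'=O_Z(1)$ from $r_*$ gives the first part of \eqref{eq:outer}. For the second part, note that $rH''=H'p_2=O_Z(1/\Lambda)$. For $r\geq\ell^{1/2}$ we have $\Lambda\asymp L$, and we integrate from $r_*$. For $r\leq\ell^{1/2}$ we use $H'=O_Z(1)$ and $|\ln r|\gtrsim L$. \qed

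\end{document}
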